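\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\inn}{{\rm in}}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\spa}{\mathop{\rm span}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
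\numberwithin{equation}{section}

\title[Asymmetric deep-water waves]{Steady periodic gravity waves on deep water: existence of asymmetric profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are steady periodic gravity waves on irrotational water of infinite depth whose profile has no axis of symmetry. Such waves were found numerically by Zufiria in 1987, with six crests per period. The waves obtained here have exactly three crests per period, of three different heights, and there are infinitely many of them. They are constructed by rounding off three consecutive corners of Stokes' highest wave on different scales.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

This paper deals with periodic waves that travel with constant speed and shape over a two-dimensional ideal fluid of infinite depth. The flow is irrotational and gravity is the only restoring force. We ask whether the profile of such a wave must be symmetric about a vertical line.

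In the existence theory, symmetry is usually imposed from the outset. This is so for irrotational waves \cite{KN78, BT03}, for waves with H\"older continuous or discontinuous vorticity \cite{CoSt04, CS11}, and for the capillary-gravity waves with $L_r$-integrable vorticity of Martin and Matioc \cite{MM13}, which were the starting point of this work. All these waves are found in spaces of even functions and have one crest per period. For gravity waves with a single crest per period nothing is lost in this way, since they are necessarily symmetric \cite{Ga65, To00, CEW07}. Waves with several crests per period were computed in \cite{ChS80} and obtained rigorously in \cite{BDT00}, but they are even as well.

In 1987 Zufiria \cite{Zu87} found numerically deep-water gravity waves with six crests per period and no axis of symmetry. Proving that asymmetric waves exist was posed as a problem in \cite[p.~91]{Ok90} and again in \cite[p.~128]{Con11}. Further computations, with surface tension, can be found in \cite{GWV17}. Rigorous results are known for the capillary-gravity Whitham equation \cite{MS24} and for flows with critical layers, where periodicity was not established \cite{KL19}. The closest result is due to Wang, Yan, and Zhou \cite{WYZ26}. They construct asymmetric periodic waves in finite depth by placing concentrated vortices asymmetrically in the fluid. For Zufiria's problem, which has no vorticity, no surface tension, and no bed, we know of no existence proof.

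Our main result, Theorem \ref{T:MT}, solves this problem and shows that three crests suffice. The mechanism is the following. When a $120^\circ$ corner of the highest wave is rounded off on a small scale $\e$, the rest of the flow is disturbed by an amount proportional to $\e^{1-i\kappa}$ and its conjugate, where $\kappa\approx0.714$. If three corners per period are rounded off on scales $\e_0,\e_1,\e_2$, then the dihedral symmetry reduces the matching conditions, to leading order, to the requirement that $\e_j\cos(\kappa\log\e_j-\delta)$ be independent of $j$, for a certain phase $\delta$. This oscillating function takes the same value at three different points. Most of the work consists in showing that the highest wave is nondegenerate and that the oscillation has nonzero amplitude.

The exponents at the corner go back to Grant \cite{Gr73}. For a single crest, the matched expansion was derived formally by Longuet-Higgins and Fox \cite{LF77, LF78}, and the rounded crest was studied rigorously by McLeod \cite{Mc97}. We use the Mellin transform in the manner of \cite{AF87, Mc97}, and a substitution of Plotnikov \cite{Pl92} which makes the linearized problem self-adjoint. The proof is not computer-assisted.

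The paper is organized as follows. Section \ref{Sec:2} contains the formulations of the problem and the main result. In Section \ref{Sec:3} we study the highest wave and the rounded crest separately. They are glued together in Section \ref{Sec:4}, which ends with the proof of Theorem \ref{T:MT}.

\section{Formulations of the deep-water wave problem and the main result}\label{Sec:2}

In a frame moving with the wave speed $c$, the velocity $(u,v)$ and the pressure $P$ satisfy
\begin{subequations}\label{eq:P}
\begin{equation}
\left\{
\begin{array}{rll}
(u-c)u_x+vu_y&=&-P_x,\\
(u-c)v_x+vv_y&=&-P_y-g,\\
u_x+v_y\ =\ u_y-v_x&=&0
\end{array}
\right.\qquad\text{for $y<\eta(x)$,}
\end{equation}
where $g>0$ and $y=\eta(x)$ is the free surface. The boundary conditions are
\begin{equation}
\left\{
\begin{array}{rlll}
P&=&P_0&\text{on $y=\eta(x)$},\\
v&=&(u-c)\eta'&\text{on $y=\eta(x)$},\\
(u,v)&\to&0&\text{as $y\to-\infty$},
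\end{array}
\right.
\end{equation}
\end{subequations}
with a constant $P_0$. By Bernoulli's law, $y_*:=\eta+((u-c)^2+v^2)/(2g)$ is constant along the surface. We call $y_*$ the {\em stagnation level}.

We work with Levi-Civita's formulation. Let $\C_-$ be the lower half-plane, with variable $\zeta$ and $\xi=\re\zeta$. We look for a periodic and bounded holomorphic function $F=\tau+i\theta$ in $\C_-$, smooth up to the boundary, such that $|\theta|<\pi/2$ and
\begin{equation}\label{LC}
N'=\sin\theta\quad\text{on $\R$},\qquad\text{where } N:=e^{3\tau}.
\end{equation}
Given such an $F$, let $z=x+iy$ be a primitive of $e^{-F}$. On $\R$ we have $y'=-\frac32(N^{2/3})'$. Hence $\im e^{-F}$ has zero mean, and $F(-i\infty)$ is real. As $\re z'>0$, the map $z$ takes $\C_-$ conformally onto the region below a periodic graph $y=\eta(x)$. Setting $u-c-iv:=-\sqrt{3g}\,e^F$, with $c:=\sqrt{3g}\,e^{F(-i\infty)}$, and defining $P$ by Bernoulli's law, we obtain a solution of \eqref{eq:P} with
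\begin{equation}\label{phys}
u<c,\qquad \eta'=-\tan\theta,\qquad y_*-\eta=\tfrac32N^{2/3}.
\end{equation}
Its period can be given any value by scaling.

Throughout the paper, $\kappa\approx 0.714$ is the positive solution of
\begin{equation}\label{kappa}
\sqrt3\,\kappa\tanh(\pi\kappa/2)=1.
\end{equation}

\begin{thm}[Existence of asymmetric waves]\label{T:MT}
Let $g>0$ and let $0<k<l$ be integers. There is a sequence of smooth solutions of \eqref{eq:P}, $2\pi$-periodic in $x$ and with $u<c$ up to the surface, whose profiles $\eta_n$ have the following properties:
\begin{itemize}
\item[$(i)$] $\eta_n$ has minimal period $2\pi$, and exactly three crests and three troughs per period;
\item[$(ii)$] the distances $d_n>d_n'>d_n''>0$ from the crests to the stagnation level satisfy
\[
d_n\to0,\qquad \frac{d_n'}{d_n}\to e^{-2\pi k/(3\kappa)},\qquad \frac{d_n''}{d_n}\to e^{-2\pi l/(3\kappa)};
\]
\item[$(iii)$] there is no $x_0\in\R$ for which $\eta_n(x_0+\cdot)$ is even.
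\end{itemize}
\end{thm}

\begin{rem}
Since $e^{2\pi/(3\kappa)}\approx18.8$, the highest crest of these waves is several hundred times closer to the stagnation level than the lowest one. This may explain why they were not seen numerically. We do not know whether an asymmetric gravity wave can have two crests per period.
\end{rem}

We shall use a variant of \eqref{LC}. Let $\T:=\R/6\pi\Z$. Functions on $\C_-$ of period $6\pi$ are regarded as functions of $e^{-i\zeta/3}$ in the unit disc, and $H^2(\T)$ is the corresponding Hardy space. For $|b|<1$ let
\[
\Pi_b(\xi):=\frac{1-|b|^2}{|e^{-i\xi/3}-b|^2}
\]
be the Poisson kernel. It is the angular derivative of an automorphism of the disc that sends $b$ to $0$. Therefore, any solution of
\begin{equation}\label{LCb}
N'=\Pi_b\sin\theta\qquad\text{on $\T$}
\end{equation}
becomes a solution of \eqref{LC} after composition with the inverse automorphism. The derivative of $\Pi_b$ at $b=0$ maps $\C$ onto $\cP:=\spa\{\cos(\xi/3),\sin(\xi/3)\}$, whose elements we extend as entire functions. Linearizing \eqref{LCb} at $b=0$ in the direction $f=\alpha+i\beta$ gives
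\begin{equation}\label{LIN}
3(N\alpha)'=\beta\cos\theta+p\sin\theta,\qquad p\in\cP.
\end{equation}

We divide $\T$ into the cells $I_j:=(2\pi j-\pi,2\pi j+\pi)$, $j\in\Z/3\Z$, and use on $I_j$ the coordinate $s:=\xi-2\pi j$. The mean over $\T$ is denoted by $\la\cdot\ra$. The Hilbert transform, on $\R$ or on $\T$, is denoted by $\cH$ and is normalized so that $\im f=\cH\re f$, up to a constant, for $f$ in the Hardy space.

Finally, we record a regularity estimate. Let $\varrho(\zeta):=\nu+\dist(\zeta,2\pi\Z)$ with $0<\nu\le1$. Suppose that $F\in H^2(\T)$ solves \eqref{LCb}, that $|b|\le1/2$, and that $M^{-1}\le N/\varrho\le M$ on $\T$. Then $|\tau'|\le 2M/\varrho$. Rescale a neighborhood of any point by $\varrho$. Privalov's theorem bounds $\theta$ in $C^{1/2}$ modulo constants, the equation then bounds $\tau'$ in $C^{1/2}$, and so on. Thus $F$ is smooth and
\begin{equation}\label{REG}
|F'|\le C\varrho^{-1},\qquad |F''|\le C\varrho^{-2}\qquad\text{in $\ov{\C}_-$},
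\end{equation}
with $C$ depending only on $M$.

\section{The highest wave and the rounded crest}\label{Sec:3}

We rely on the following three results.
\begin{itemize}
\item[(A)] There are numbers $\nu_n\searrow0$ and $2\pi$-periodic solutions $F_n$ of \eqref{LC} such that $\theta_n$ is odd, $N_n(0)=\nu_n$, and $0<\theta_n<0.55$ on $(0,\pi)$. See \cite{KN78} for existence and \cite{Am87} for the bound, which is $31.15^\circ$. They satisfy Nekrasov's equation
\begin{equation}\label{NEK}
\theta(s)=\frac1{3\pi}\int_0^\pi\log\left|\frac{\sin((s+t)/2)}{\sin((s-t)/2)}\right|\frac{N'(t)}{N(t)}\,dt.
\end{equation}
\item[(B)] A locally uniform limit $\theta_e$ of $(\theta_n)$ on $(0,\pi]$ solves \eqref{NEK} with $N(s)=\int_0^s\sin\theta_e$, and $\theta_e(s)=\pi/6+O(s^{4/5})$ as $s\searrow0$. See \cite{To78, AFT82} and, for the rate, \cite{AF87}, where the exponent is $0.802\ldots$.
\item[(C)] If $N(s)=\int_0^s\sin\theta$, then $\theta=\pi/6$ is the only solution of
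\begin{equation}\label{NEKi}
\theta(s)=\frac1{3\pi}\int_0^\infty\log\left|\frac{s+t}{s-t}\right|\frac{N'(t)}{N(t)}\,dt,\qquad s>0,
\end{equation}
with $0<\inf\theta\le\sup\theta\le\pi/3$, cf. \cite{AFT82}.
\end{itemize}
The solution in (C) is the corner flow $F_c(\zeta):=\frac13\log(i\zeta/2)$, for which $N_c=|s|/2$.

\begin{lemma}[The outer and inner solutions]\label{L:1}
Along a subsequence, $F_n\to F_e$ locally uniformly in $\ov\C_-\setminus2\pi\Z$, and $F_n(\nu_n\zeta)-\frac13\log\nu_n\to F_\inn(\zeta)$ locally uniformly in $\ov\C_-$. The limits solve \eqref{LC} in their domains, with $N_e(0)=0$ and $N_\inn(0)=1$. Moreover:
\begin{itemize}
\item[$(i)$] $N_e(s)\ge0.19s$ on $(0,\pi]$, and $N_\inn(s)\ge s/10$ on $(0,\infty)$;
\item[$(ii)$] $N_e\cos\theta_e$ is nondecreasing on $(0,\pi)$, and $N_\inn\cos\theta_\inn$ on $(0,\infty)$;
\item[$(iii)$] $\theta_e>0$ on $(0,\pi)$, $\theta_e'(\pi)<0$, $\theta_\inn>0$ on $(0,\infty)$, $\theta_\inn'(0)>0$, and $\theta_\inn(s)\to\pi/6$ as $s\to\infty$.
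\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu:=0.55/\sin(0.55)$, so that $3\pi\mu<10$ and $\theta_n\le\mu\sin\theta_n$ on $(0,\pi)$. The harmonic function $\theta_n$ is positive for $0<\re\zeta<\pi$, and its normal derivative on $\R$ is $\sin\theta_n/(3N_n)$. For $a\in(0,\pi]$, Green's formula with the function $\sin(\pi\re\zeta/a)e^{\pi\im\zeta/a}$ in the half-strip $0<\re\zeta<a$ gives
\begin{equation}\label{test}
\int_0^a\sin\Big(\frac{\pi s}a\Big)\Big(1-\frac{a}{3\pi\mu N_n(s)}\Big)N_n'(s)\,ds\ge0.
\end{equation}
As $N_n$ is increasing, $N_n(a)\ge a/10$. Hence $N_n$ is comparable to $\nu_n+|s|$, and \eqref{REG} yields the convergence. By dominated convergence, \eqref{test} holds for $N_e$, and $\theta_\inn$ solves \eqref{NEKi}.

Put $r(s):=3\pi\mu N_e(s)/a$. By \eqref{test}, $r(a)>1$. Since $N_e\le s\sin(0.55)$, we have $\pi s/a\ge0.6\,r$. Let $m>0$ be the maximum of $\sin(\pi s/a)$ on $\{r\ge1\}$. Then $\sin(\pi s/a)\ge m\sin(0.6\,r)$ on $\{r\le1\}$, and \eqref{test} implies
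\[
r(a)-1-\log r(a)\ge\int_0^1\sin(0.6\,r)\Big(\frac1r-1\Big)dr\ge0.29>0.9-\log1.9.
\]
Thus $r(a)>1.9$, which proves $(i)$.

For the wave $F_n$, the pressure is a positive multiple of $-e^{2\tau}/2-y/3$ up to an additive constant. It is superharmonic, constant on $\R$, and tends to $+\infty$ at great depth. Hopf's lemma gives
\begin{equation}\label{rho}
\rho:=\frac{\cos\theta}{3N}-\theta'>0.
\end{equation}
So $(N\cos\theta)'=(\cos\theta-N\theta')\sin\theta>0$ on $(0,\pi)$, and $(ii)$ follows in the limit.

The sign conditions in $(iii)$ follow from \eqref{NEK} and \eqref{NEKi}, whose kernels are positive and vanish only to first order at $s=\pi$ and $s=0$, respectively. Finally, let $R_n\to\infty$. By \eqref{REG}, a subsequence of $\theta_\inn(R_n\,\cdot)$ converges to a solution of \eqref{NEKi} with $N(s)=\int_0^s\sin\theta\in[s/10,s]$. Then $N(20s)\ge2N(s)$, so \eqref{NEKi} gives $\inf\theta>0$. By (C), the limit is $\pi/6$.
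\end{proof}

By (B) and the Poisson formula, and by interpolation with \eqref{REG},
\begin{equation}\label{Fe}
F_e-F_c=O(|\zeta|^{4/5}),\qquad F_e'=\frac{1+o(1)}{3\zeta}\qquad\text{as $\zeta\to0$}.
\end{equation}

To each of $F_c$, $F_\inn$, $F_e$ we associate the operator
\begin{equation}\label{T}
T\beta(s):=\frac1{3N(s)}\int_0^s\beta\cos\theta\,dt .
\end{equation}
The operators $T_c$ and $T_\inn$ act on $L_2(\R)$, and $T_e$ acts cell by cell on $L_2(\T)$. They are bounded by Hardy's inequality.

We study $T_c$ with the Mellin transform $\wh\varphi(m):=\int_0^\infty\varphi(s)s^{-m-1}ds$, and write $\lambda:=m+1$. The space $L_2$ corresponds to the line $\re\lambda=1/2$. The multiplier of $T_c$ is $1/(\sqrt3\lambda)$. That of $\cH$ is $-\cot(\pi\lambda/2)$ on even functions and $\tan(\pi\lambda/2)$ on odd functions. The equation $\varphi=\cH(T_c\varphi+h)$ therefore reads $\wh\varphi=M_1\wh h$ for even $h$ and $\wh\varphi=M_2\wh h$ for odd $h$, where
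\[
M_1(\lambda):=\frac{-\sqrt3\lambda}{\sqrt3\lambda\tan(\pi\lambda/2)+1},\qquad
M_2(\lambda):=\frac{\sqrt3\lambda}{\sqrt3\lambda\cot(\pi\lambda/2)-1}.
\]
If $\lambda\ne0$ is a zero of $\sqrt3\lambda\tan(\pi\lambda/2)+t$, with $t\in[0,1]$, or of $\sqrt3\lambda\cot(\pi\lambda/2)-1$, then $\lambda^2$ is an eigenvalue of a self-adjoint Sturm--Liouville problem on $(0,\pi/2)$. So $\lambda$ is real or imaginary. Inspecting the two axes, we find that:
\begin{itemize}
\item the only poles of $M_1$ in $|\re\lambda|\le3/2$ are the simple poles $\pm i\kappa$, and $M_1(0)=M_1(1)=0$;
\item $M_2$ has no poles in $1/2\le\re\lambda\le3/2$.
\end{itemize}
Both functions are bounded in these strips away from the poles. The poles $\pm i\kappa$ correspond to the solutions
\[
V_Z(\zeta):=Z(i\zeta)^{-1+i\kappa}+\ov Z(i\zeta)^{-1-i\kappa},\qquad Z\in\C,
\]
of \eqref{LIN} with $F=F_c$ and $p=0$.

\begin{lemma}\label{L:2}
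$(i)$ The operator $1-\cH T_c$ is an isomorphism of $L_2(\R)$. For $t\in[0,1]$, the operator $1-t\cH T_c$ is an isomorphism of the subspace of odd functions.

$(ii)$ Let $\varphi,h\in L_2(\R)$ satisfy $\varphi=\cH(T_c\varphi+h)$, and let $h=h_0+O(|s|^{3/10})$ near $0$, with $h_0\in\R$. Then $\int_\R\varphi^2|s|^{-3/2}ds<\infty$.
\end{lemma}

\begin{proof}
The multipliers in $(i)$ have no zeros on $\re\lambda=1/2$ and tend to $1$ at infinity. For $(ii)$, the Mellin transforms of the even and odd parts of $h-h_0{\bf 1}_{[-1,1]}$ belong to the Hardy space of the strip $1/2<\re\lambda<5/4$. The indicator function contributes $-h_0M_1(\lambda)/(\lambda-1)$, which belongs to this space because $M_1(1)=0$. The claim follows from the Paley--Wiener theorem.
\end{proof}

\begin{lemma}[The far field of the crest]\label{L:3}
Let $E:=F_\inn-F_c$. There is a constant $C_*\in\C$ such that
\begin{equation}\label{far}
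E(\zeta)=V_{C_*}(\zeta)+O(|\zeta|^{-7/4})\qquad\text{as $\zeta\to\infty$ in $\ov\C_-$}.
\end{equation}
In particular, $|\im E(s)|\le C/(1+|s|)$ on $\R$, and $N_\inn(s)-|s|/2$ is bounded.
\end{lemma}

\begin{proof}
For $s>0$ set $N:=N_\inn$, $\varphi:=\theta_\inn-\pi/6$, and $\cA\varphi:=s^{-1}\int_0^s\varphi$. We have
\[
w:=\frac{2N}s-1=\sqrt3\cA\varphi+w_1,\qquad
w_1:=\frac2s\Big(1+\int_0^s\Big(\sin\theta_\inn-\frac12-\frac{\sqrt3}2\varphi\Big)dt\Big).
\]
The function $h:=sN'/N-1-\sqrt3(\varphi-\cA\varphi)$ is bounded, and for $s\ge1$
\begin{equation}\label{h}
h=-w_1+O(\varphi^2+w^2),\qquad |h|\le C(s^{-1}+\varphi^2+\cA\varphi^2).
\end{equation}

In the variable $t=\log s$, equation \eqref{NEKi} reads $\varphi=k*(sN'/N-1)$. Here $k(t):=\frac1{3\pi}\log\coth(|t|/2)$ has the transform $\tan(\pi m/2)/(3m)$. By Wiener's lemma, $\varphi=R*h$, where $R$ is integrable and $\wh R(m)=M_1(m+1)/(3m)$. On vertical lines, $\wh R=O(|m|^{-1})$ and $\wh R'=O(|m|^{-2})$. Moving the line of integration to $\re m=-2$, we get
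\begin{equation}\label{R}
R(t)=\re\big(c_1e^{(-1+i\kappa)t}\big)+O(e^{-2t})\qquad\text{for $t\ge1$}.
\end{equation}

Let $\|\cdot\|_L$ be the supremum norm with weight $\min\{1+s,L\}^{7/8}$. The operators $\cA$ and $R\,*$ are bounded in this norm, uniformly in $L\geq1$. As $\varphi(s)\to0$ for $s\to\infty$, \eqref{h} gives $\|\varphi\|_L\le C_\delta+\delta\|\varphi\|_L$ for every $\delta>0$. Hence $\varphi=O(s^{-7/8})$. Consequently $w_1=c_2/s+O(s^{-7/4})$ and $h=-c_2/s+O(s^{-7/4})$.

We insert this and \eqref{R} into $\varphi=R*h$. The coefficient of the non-oscillating term $1/s$ is $-c_2\wh R(-1)=0$. We conclude that $\varphi=\im V_{C_*}+O(s^{-7/4})$ for some $C_*\in\C$. Since $V_{C_*}$ solves the linearized equation at the corner,
\[
\re E=\tfrac13\log(1+w)=\re V_{C_*}+c_3/s+O(s^{-7/4}).
\]

The function $\wt E(\zeta):=E(\zeta)-V_{C_*}(\zeta-i)$ has bounded imaginary part and boundary values in $L_2$. So it belongs to $H^2(\C_-)$, and its Fourier transform vanishes on a half-line. On the other hand, $\wt E(s)-c_3/(1+|s|)$ is integrable, and the Fourier transform of $1/(1+|s|)$ is unbounded on both sides of $0$. Hence $c_3=0$. The Poisson formula for $(\zeta-i)^{7/4}\wt E$ now gives \eqref{far}.
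\end{proof}

We next recall Plotnikov's substitution \cite{Pl92}, in the form that we need. Let $F$ solve \eqref{LC}, let $f=\alpha+i\beta$ and $p$ be holomorphic with $p$ real on $\R$, and let $X$ be a primitive of $(f-p)e^{-F}$. Then, on $\R$,
\begin{equation}\label{PL1}
(\im X)'=(3N^{2/3}\alpha)'-N^{-1/3}\big(3(N\alpha)'-\beta\cos\theta-p\sin\theta\big).
\end{equation}
Define $\psi$ by $\im X=3N^{2/3}\alpha-3\psi$, and put $G:=e^FX$. Then
\[
\tau'\re G=\frac{\cos\theta}{3N}\im G-\alpha+N^{-2/3}\psi.
\]
Since $G'=F'G+f-p$, we obtain, with $\rho$ as in \eqref{rho},
\begin{equation}\label{PL2}
(\re G)'=\rho\im G-p+N^{-2/3}\psi.
\end{equation}

\begin{prop}[Nondegeneracy of the crest]\label{P:1}
The kernel of $1-\cH T_\inn$ in $L_2(\R)$ is spanned by $\theta_\inn'$. Moreover, $C_*\ne0$.
\end{prop}

\begin{proof}
We omit the subscript of $F_\inn$. By \eqref{REG}, $F'\in H^2(\C_-)$, and $\tau'=T_\inn\theta'$. So $\theta'$ is in the kernel.

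Let $\beta$ be any element of the kernel, and set $\alpha:=T_\inn\beta$. Then $f=\alpha+i\beta\in H^2(\C_-)$ is locally H\"older continuous and $\alpha(0)=0$. As $\theta'(0)\ne0$, we may subtract a multiple of $F'$ and assume that $f(0)=0$. Then $f^2/\zeta\in H^1(\C_-)$, so its integral over $\R$ vanishes. Taking imaginary parts,
\[
0=\int_\R\frac{2\alpha\beta}s\,ds=3\int_\R\frac{((N\alpha)^2)'}{sN\cos\theta}\,ds=-3\int_\R\Big(\frac1{sN\cos\theta}\Big)'(N\alpha)^2\,ds.
\]
There are no boundary terms, since $\alpha=O(|s|^{3/2})$ at $0$ and $\alpha=O(|s|^{-1/2})$ at infinity. By Lemma \ref{L:1}\,$(ii)$, the last derivative is negative for $s\neq0$. Thus $f=0$.

We claim that $1-\cH T_\inn$ is an isomorphism on odd functions. Let $t\in[0,1]$, and let $\beta_n\rightharpoonup0$ be odd with $\beta_n-t\cH T_\inn\beta_n\to0$. Then $T_\inn\beta_n\to0$ in $L_{2,loc}$. The equation gives $\beta_n\to0$ in $L_{2,loc}$, and hence $T_c\beta_n\to0$ in $L_{2,loc}$. By Lemma \ref{L:3}, $|(T_\inn-T_c)\beta_n|\le C/|s|$ for $|s|\ge1$. Therefore $(T_\inn-T_c)\beta_n\to0$ in $L_2$, and $\beta_n\to0$ by Lemma \ref{L:2}\,$(i)$. So $1-t\cH T_\inn$ is semi-Fredholm for all $t\in[0,1]$, and its index is zero. As $\theta'$ is even, the claim follows.

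Assume now that $C_*=0$. Let $z$ be the primitive of $e^{-F}$ with $z(0)=-3i/2$, so that $\im z=-\frac32N^{2/3}$ on $\R$. By \eqref{far},
\[
z=\tfrac32\zeta e^{-F_c}+{\rm const.}+O(|\zeta|^{2/3-7/4}).
\]
The constant is imaginary by symmetry, and the formula for $\im z$ shows that it is zero. Hence
\[
G_0:=\tfrac23e^Fz-\zeta=O(|\zeta|^{-3/4}).
\]
Relation \eqref{PL2}, with $f=-1/3$, $p=-1$, $X=2z/3$, and $\psi=0$, gives $(\re G_0)'=\rho\im G_0$. Note that $\im G_0$ is even on $\R$ and $\im G_0(0)=-1$.

Given an even $\psi\in C_0^\infty(\R)$, put $\chi:=N^{-1}\int_0^sN^{1/3}\psi'\in L_2(\R)$. By the claim we can solve $\beta=\cH\alpha$, with $\alpha:=T_\inn\beta+\chi$. For $f=\alpha+i\beta$ and $p=0$, relation \eqref{PL1} allows us to choose $X$ with $\im X=3N^{2/3}\alpha-3\psi$. As $|f|\le C|\im\zeta|^{-1/2}$, we have $G=e^FX=O(|\zeta|^{1/2})$ at infinity. So $G_0G'=G_0f+G_0F'G$ belongs to $H^1(\C_-)$. Integrating by parts and using \eqref{PL2},
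\[
0=\im\int_\R G_0G'\,ds=\int_\R\im G_0\,\big((\re G)'-\rho\im G\big)ds=\int_\R N^{-2/3}\psi\im G_0\,ds.
\]
As $\psi$ is an arbitrary even function, $\im G_0=0$. This is a contradiction.
\end{proof}

In the next result $\alpha$ is allowed to jump at the endpoints of the cells.

\begin{prop}[Nondegeneracy of the highest wave]\label{P:2}
Let $f=\alpha+i\beta\in H^2(\T)$ and $p\in\cP$ solve \eqref{LIN}, with $F=F_e$, on each of the six half-cells $0<\pm s<\pi$. Then $f=0$ and $p=0$.
\end{prop}

\begin{proof}
We omit the subscript of $F_e$. Since $\alpha\in L_2$, the constants of integration vanish:
\[
\alpha=T_e\beta+\frac1{3N}\int_0^sp\sin\theta\,dt.
\]
By \eqref{Fe}, we have $\alpha=T_c\beta+p(2\pi j)/3+O(|s|^{3/10})$ near the center of $I_j$. Let $\chi$ be a cut-off function equal to $1$ near $s=0$. On the line, $\chi\beta-\cH(\chi\alpha)$ belongs to $L_2$ and is smooth near $0$, so it is the Hilbert transform of a function with the same properties. Lemma \ref{L:2}\,$(ii)$ therefore applies to $\chi\beta$. It gives $\beta|s|^{-3/4}\in L_2$, and then
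\[
\wt\alpha:=\alpha-p/3=O(|s|^{1/4}).
\]

Let $\wt f:=f-p/3=\wt\alpha+i\beta$ and $\gamma:=\cot(\zeta/2)$. As $\gamma\wt f^2$ is integrable on $\T$, the function $e^{-2i\zeta/3}\gamma\wt f^2$ belongs to the Hardy space $H^1$. Since $\gamma=i+O(e^{-i\zeta})$ as $\im\zeta\to-\infty$, comparing constant Fourier coefficients gives $\la\gamma\wt f^2\ra=i\la\wt f^2\ra$. Together with $\la f^2\ra=\la f\ra^2$, this yields
\begin{equation}\label{id}
\la2\gamma\wt\alpha\beta\ra=\la\wt\alpha^2-\beta^2\ra=\la\wt\alpha\ra^2-\la\beta\ra^2-\tfrac23\la\wt\alpha p\ra-\tfrac19\la p^2\ra.
\end{equation}

With $n:=N/\cos\theta$, equation \eqref{LIN} reads $\beta=3(N\wt\alpha)'/\cos\theta+np'$. We insert this into \eqref{id} and integrate by parts on each half-cell. The boundary terms vanish, because $\wt\alpha=0$ at $s=0$ and $\gamma=0$ at $s=\pm\pi$. By Lemma \ref{L:1}\,$(ii)$,
\[
-3N^2\Big(\frac\gamma{N\cos\theta}\Big)'\ge-3n\gamma'=\frac{3n}{2\sin^2(s/2)}=:Q.
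\]
We arrive at
\begin{equation}\label{ineq}
\la Q\wt\alpha^2\ra+\tfrac23\la\wt\alpha(p+3\gamma np')\ra+\tfrac19\la p^2\ra\le\la\wt\alpha\ra^2.
\end{equation}

Next we estimate
\[
\Lambda:=\Big\la\frac{1+\gamma^2n^2}Q\Big\ra=\frac2{3\pi}\int_0^\pi\Big(\frac{\sin^2(s/2)}n+n\cos^2(s/2)\Big)ds.
\]
By Lemma \ref{L:1}\,$(i)$ and (A), $0.19s\le n\le s$. In this range the integrand is largest for $n=0.19s$, because $0.19s^2\le\tan^2(s/2)$. Moreover,
\[
\frac1\pi\int_0^\pi\frac{\sin^2(s/2)}s\,ds<0.263,\qquad\frac1\pi\int_0^\pi s\cos^2(s/2)\,ds=\frac\pi4-\frac1\pi<0.468.
\]
Hence $\Lambda\le\frac23(0.263/0.19+0.468\cdot0.19)<1$.

The problem is invariant under translation by $2\pi$. Splitting off the average of the three translates, we may assume that either $p=0$ or $\la\wt\alpha\ra=0$. If $p=0$, then $\la\wt\alpha\ra^2\le\Lambda\la Q\wt\alpha^2\ra$, and \eqref{ineq} gives $\wt\alpha=0$. Suppose that $\la\wt\alpha\ra=0$. For fixed $s$, the average of $(p+3\gamma np')^2$ over the three cells is $(1+\gamma^2n^2)\la p^2\ra$. Completing the square in \eqref{ineq}, we get $(1-\Lambda)\la p^2\ra\le0$. So $p=0$, and again $\wt\alpha=0$. Finally, $\beta=0$ by \eqref{LIN}.
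\end{proof}

\section{Waves with three different crests}\label{Sec:4}

In this section $\e$ runs through the sequence $e^{-2\pi n/\kappa}$, with $n$ a large integer, so that $\e^{i\kappa}=1$. We set
\[
\e_j:=\e e^{t_j},\qquad t=(t_0,t_1,t_2)\in\R^3.
\]
All estimates are uniform for $t$ in a fixed compact set, and $\|\cdot\|$ is the norm of $L_2(\T)$.

The functions $\omega_j(\zeta):=6\tan((\zeta-2\pi j)/6)$ have period $6\pi$ and map $\C_-$ into itself. As an approximate solution we take
\[
F_a=\tau_a+i\theta_a:=F_e+\sum_{j=0}^2E(\omega_j/\e_j)\in H^2(\T).
\]
Each term of $\theta_a$ is odd about some point, so that $\theta_a=\cH\tau_a$. On $I_j$ we define
\[
N_a:=\e_j+\int_0^s\sin\theta_a\,dt,
\]
which is only approximately equal to $e^{3\tau_a}$.

\begin{lemma}\label{L:4}
The function $N_a$ is comparable to $\e+|s|$, and $\|\tau_a-\frac13\log N_a\|\le C\e$. On each cell,
\begin{equation}\label{neck}
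\Big|\theta_a-\frac\pi6\,{\rm sign}\,s\Big|+\Big|\frac{2N_a}{|s|}-1\Big|\le C\Big(\frac\e{|s|}+|s|^{4/5}\Big).
\end{equation}
Moreover, as $\e\to0$, we have $(\theta_a,N_a)\to(\theta_e,N_e)$ locally uniformly for $s\ne0$. In the variable $s/\e_j$, we have $(\theta_a,N_a/\e_j)\to(\theta_\inn,N_\inn)$ locally uniformly.
\end{lemma}

\begin{proof}
Consider $0<s<\pi$ in $I_j$, the case $s<0$ being the same. Here $\omega:=\omega_j$ satisfies $\omega'=1+O(s^2)$. By Lemma \ref{L:3}, the other two terms of the sum in $F_a$ are $O(\e)$, and $|\im E(\omega/\e_j)|\le C\e/(\e+s)$. Together with \eqref{Fe}, this gives
\[
\sin\theta_a=\sin\theta_e+\sin\theta_\inn(\omega/\e_j)-\frac12+O\Big(\frac{\e s^{4/5}}{\e+s}+\e\Big).
\]
Let $D:=\e_jN_\inn(\omega/\e_j)-\omega/2$, which is $O(\e)$. Integration yields $N_a=N_e+D+O(\e s^{4/5})$. On the other hand,
\[
e^{3\tau_a}=N_e\Big(1+\frac{2D}\omega\Big)(1+O(\e))=N_e+D+O(\e s^{4/5}+\e^2),
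\]
and the middle expression is comparable to $\e+s$. Therefore
\[
\Big|\tau_a-\frac13\log N_a\Big|\le C\,\frac{\e s^{4/5}+\e^2}{\e+s},
\]
and the right-hand side has $L_2$-norm $O(\e)$. The other assertions follow from the same formulas.
\end{proof}

We now solve \eqref{LCb} on each cell, allowing $N$ to jump between the cells. Given $\varphi\in L_2(\T)$ and a small $b\in\C$, we put
\begin{equation}\label{N}
\theta:=\theta_a+\varphi,\qquad N:=\e_j+\int_0^s\Pi_b\sin\theta\,dt\quad\text{on $I_j$}.
\end{equation}
We look for $(\varphi,b,\vartheta)\in L_2(\T)\times\C\times\R$ such that
\begin{equation}\label{FP}
\theta-\tfrac13\cH\log N-\vartheta=0,\qquad \ell_j\varphi:=\e_j^{-1/2}\int_{2\pi j-\e_j}^{2\pi j+\e_j}\varphi\,d\xi=0\quad\text{for $j=0,1,2$}.
\end{equation}
Let $T_a$ be defined by \eqref{T} with $(\theta_a,N_a)$, and let $S_ap:=(3N_a)^{-1}\int_0^sp\sin\theta_a$. The linearization of \eqref{FP} at $0$ is the operator $\kL_\e:L_2(\T)\times\cP\times\R\to L_2(\T)\times\R^3$ given by
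\[
\kL_\e(\varphi,p,\vartheta):=\big(\varphi-\cH(T_a\varphi+S_ap)-\vartheta,\ \ell_0\varphi,\ \ell_1\varphi,\ \ell_2\varphi\big).
\]

\begin{lemma}\label{L:5}
For small $\e$, the operator $\kL_\e$ is invertible and $\kL_\e^{-1}$ is bounded uniformly in $\e$.
\end{lemma}

\begin{proof}
The operators $T_a$, $S_a$, $\ell_j$ are uniformly bounded. For fixed $\e$, $T_a$ is compact, so $\kL_\e$ is Fredholm of index zero. It thus suffices to show that if $\e\to0$ along a sequence, $(\varphi_\e,p_\e,\vartheta_\e)$ is bounded, and $\kL_\e(\varphi_\e,p_\e,\vartheta_\e)\to0$, then $(\varphi_\e,p_\e,\vartheta_\e)\to0$.

By Lemma \ref{L:4}, any weak limit $(\beta,p,\vartheta)$ gives a solution of the problem in Proposition \ref{P:2}, with $\vartheta=\la\beta\ra$. Hence $\varphi_\e\rightharpoonup0$, $p_\e\to0$, $\vartheta_\e\to0$, and
\begin{equation}\label{app}
\|\varphi_\e-\cH T_a\varphi_\e\|\to0.
\end{equation}
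Likewise, any weak limit $\beta\in L_2(\R)$ of $\e_j^{1/2}\varphi_\e(2\pi j+\e_j\,\cdot)$ satisfies $\beta=\cH T_\inn\beta$ and $\int_{-1}^1\beta=0$. Since $\int_{-1}^1\theta_\inn'>0$, Proposition \ref{P:1} gives $\beta=0$.

Fix $R>1$. As $T_a$ is an integral operator, these two weak convergences imply that $T_a\varphi_\e\to0$ in $L_2$ on the set where $|s|\le2R\e$ or $|s|\ge1/(2R)$. The kernel of $\cH$ is smooth off the diagonal, so \eqref{app} then shows that
\begin{equation}\label{conc}
\varphi_\e\to0\quad\text{in $L_2$ on the set where $|s|\le R\e$ or $|s|\ge1/R$}.
\end{equation}

Let $\varphi_{\e,j}\in L_2(\R)$ be the restriction of $\varphi_\e$ to $I_j$, written in the variable $s$ and extended by zero. Then $T_c\varphi_{\e,j}$ also tends to zero in $L_2$ on the set in \eqref{conc}. On the complementary set, \eqref{neck}, \eqref{conc}, and Hardy's inequality bound the $L_2$-norm of $T_a\varphi_\e-T_c\varphi_{\e,j}$ by $CR^{-4/5}+o(1)$. As $R$ is arbitrary, $T_a\varphi_\e-T_c\varphi_{\e,j}\to0$ in $L_2(I_j)$.

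All these functions concentrate at the centers of the cells, where the kernels of $\cH$ on $\T$ and on $\R$ differ by a smooth function. So \eqref{app} implies $\varphi_{\e,j}-\cH T_c\varphi_{\e,j}\to0$ in $L_2(\R)$. By Lemma \ref{L:2}\,$(i)$, $\varphi_{\e,j}\to0$.
\end{proof}

\begin{prop}\label{P:3}
For small $\e$, problem \eqref{FP} has a solution which depends continuously on $t$. The function $F:=\frac13\log N+i\theta$ belongs to $H^2(\T)$, and
\begin{equation}\label{est}
\|F-F_a\|+|b|\le C\e,\qquad |N/N_a-1|\le C\e^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{L:4}, the left-hand side of \eqref{FP} is $O(\e)$ at $0$. On a ball of radius $M\e$ we have
\[
|N-N_a|\le C\Big(\Big|\int_0^s|\varphi|\,dt\Big|+|b||s|\Big)\le CM\e^{1/2}(\e+|s|).
\]
For $\dot\varphi\in L_2(\T)$ we also have
\[
\Big\|\frac1N\int_0^s(\cos\theta-\cos\theta_a)\dot\varphi\,dt\Big\|\le C\Big\|\frac1{\e+|s|}\Big\|\,\|\varphi\|\,\|\dot\varphi\|\le CM\e^{1/2}\|\dot\varphi\|.
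\]
The terms involving $b$ are estimated in the same way. With Hardy's inequality, it follows that on this ball the derivative of \eqref{FP} differs from $\kL_\e$ by $O(M\e^{1/2})$. By Lemma \ref{L:5}, the contraction principle applies for a large fixed $M$ and small $\e$. The fixed point is continuous in $t$, because $\theta_a\in L_2(\T)$ and the functionals $\ell_j$ are. The estimates \eqref{est} follow from the first inequality above, Hardy's inequality, and Lemma \ref{L:4}.
\end{proof}

It remains to choose $t$ so that the three jumps
\[
J_j(\e,t):=N(2\pi j+\pi+0)-N(2\pi j+\pi-0)
\]
vanish. They are continuous functions of $t$.

\begin{prop}[The matching conditions]\label{P:4}
There is a constant $K\in\C\setminus\{0\}$ such that, as $\e\to0$,
\begin{equation}\label{J}
\e^{-1}J_j(\e,t)\to\Phi(t_{j+1})-\Phi(t_j),\qquad\text{where } \Phi(r):=\re\big(KC_*e^{(1-i\kappa)r}\big),
\end{equation}
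locally uniformly in $t$.
\end{prop}

\begin{proof}
Let $\cS$ be the real vector space of all triples $(f,p,Z)$, with $p\in\cP$ and $Z\in\C^3$, such that
\[
f-\sum_{j=0}^2V_{Z_j}(\omega_j)\in H^2(\T)
\]
and $f=\alpha+i\beta$ solves \eqref{LIN}, with $F=F_e$, on each half-cell. By Proposition \ref{P:2}, an element of $\cS$ is determined by $Z$.

Let $\e\to0$ and $t=t(\e)\to t^0$. By \eqref{far} and \eqref{est}, along a subsequence $(\Pi_b-1)/\e$ converges to some $p\in\cP$, and $(F-F_e)/\e$ converges to some $f$, weakly in $L_2$ away from the centers of the cells. We have $(f,p,Z)\in\cS$ with
\begin{equation}\label{Z}
Z_j=C_*e^{(1-i\kappa)t_j^0}.
\end{equation}
Indeed, on the sets $\delta\le\pm s\le\pi$ the quotient $(N-N_e)/\e$ is bounded in $W^1_2$ by \eqref{N}. It therefore converges there uniformly to $3N_e\alpha$, and \eqref{N} turns into \eqref{LIN}. In particular, $J_j/\e$ converges to the jump $\dot J_j$ of $3N_e\alpha$ at $2\pi j+\pi$.

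Since $C_*\ne0$, the vectors \eqref{Z} span $\C^3$ over $\R$. So every $Z\in\C^3$ occurs in $\cS$, and $\dot J_j$ is a real-linear function of $Z$. The space $\cS$ is invariant under translation by $2\pi$ and under the reflection $f(\zeta)\mapsto\ov{f(2\pi-\ov\zeta)}$. This reflection exchanges $Z_0$ and $Z_1$, fixes $Z_2$, and changes the sign of $\dot J_0$. Consequently
\[
\dot J_j=\re\big(K(Z_{j+1}-Z_j)\big)
\]
for some $K\in\C$. This proves \eqref{J}.

Assume now that $K=0$, and take an element of $\cS$ with $Z_0+Z_1+Z_2=0$. Then $f$ has no jumps, so it is smooth on $\R\setminus2\pi\Z$. By uniqueness, its three translates add up to zero. Therefore $(f-p)e^{-F_e}$ has a periodic primitive $X$.

We describe $X$ near $2\pi j$, which we move to the origin. There $f=V_{Z_j}+h$, where $h$ has boundary values in $L_2$ and $|h|\le C|\im\zeta|^{-1/2}$. We integrate along the imaginary axis and along circles. With \eqref{Fe}, we get
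\begin{equation}\label{X}
X=e^{-F_c}B_j+X_j+O(|\zeta|^{1/6}),\qquad iB_j:=Y_j(i\zeta)^{i\kappa}+\ov{Y_j}(i\zeta)^{-i\kappa},
\end{equation}
where $Y_j:=Z_j/(i\kappa-1/3)$ and $X_j\in\C$.

By \eqref{PL1}, $\im X-3N_e^{2/3}\alpha$ is constant between consecutive points of $2\pi\Z$. The same relation for $F_c$, together with homogeneity, gives $\im(e^{-F_c}B_j)=3N_c^{2/3}\re V_{Z_j}$ on $\R\setminus\{0\}$. By \eqref{X}, the constants on both sides of $2\pi j$ are thus equal to $\im X_j$. So all the constants agree, and we can choose $X$ such that they vanish.

Let $q\in\cP$ satisfy $q'=p$, and put $G:=e^{F_e}X+q$ and $U:=\im G$. By \eqref{PL2}, the harmonic function $U$ satisfies
\[
\p_nU=\rho U\qquad\text{on $\R\setminus2\pi\Z$},
\]
where $\p_n$ is the outer normal derivative. As $F_e$ has period $2\pi$, the growing terms of $e^{F_e}X$ and $q$ cancel when $\im\zeta\to-\infty$. Hence $U$ is bounded at great depth and $\nabla U\to0$ there. Near $2\pi j$, write $i\zeta=re^{i\phi}$. By \eqref{X} and \eqref{Fe},
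\[
U=-2\cosh(\kappa\phi)\re(Y_jr^{i\kappa})+o(1),\qquad G'=B_j'+o(r^{-1})+O(|\im\zeta|^{-1/2}).
\]

Take $Z\ne0$, and let $U_1$ and $U_2$ be the functions which belong to $Z$ and to $iZ$. We apply Green's formula to $U_1$ and $U_2$ in one period of $\C_-$, with half-discs of radius $r$ about the points $2\pi j$ removed. Only the semicircles contribute. Letting $r\to0$, we obtain
\[
4\kappa\sum_{j=0}^2|Y_j|^2\int_{-\pi/2}^{\pi/2}\cosh^2(\kappa\phi)\,d\phi=0,
\]
which is impossible. Hence $K\ne0$.
\end{proof}

The conservation of momentum makes one of the three conditions redundant.

\begin{lemma}\label{L:6}
For small $\e$, if $J_0=J_1=0$, then $J_2=0$.
\end{lemma}

\begin{proof}
The functions $e^{\pm F}$ are bounded and holomorphic in the disc. Let $\tau_b+i\theta_b$ be the value of $F$ at $b$. The Poisson formula gives $\la\Pi_be^{\pm\tau}\sin\theta\ra=e^{\pm\tau_b}\sin\theta_b$. With \eqref{N}, it follows that
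\[
\sum_{j=0}^2\int_{I_j}\big(N^{1/3}-e^{2\tau_b}N^{-1/3}\big)N'\,d\xi=0.
\]
So the three jumps of $\Xi(N):=\frac34N^{4/3}-\frac32e^{2\tau_b}N^{2/3}$ add up to zero. As $\e\to0$, the one-sided values of $N$ at the endpoints of the cells tend to $N_e(\pi)$, and $\tau_b\to\la\tau_e\ra<\tau_e(\pi)$. Hence $\Xi$ is strictly increasing near $N_e(\pi)$, and the claim follows.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{T:MT}]
By Propositions \ref{P:1} and \ref{P:4}, we have $KC_*\ne0$. So $\Phi$ is a nonzero multiple of $e^r\sin(\kappa(r-r_*))$ for some $r_*\in\R$. We fix $t_1:=r_*$ and let $(t_0,t_2)$ vary in the square
\[
|t_0-r_*+k\pi/\kappa|\le1/\kappa,\qquad|t_2-r_*+l\pi/\kappa|\le1/\kappa.
\]
By \eqref{J}, $\e^{-1}(J_0,J_1)\to(-\Phi(t_0),\Phi(t_2))$ uniformly on this square. Each component of the limit has opposite signs on one pair of opposite sides. For small $\e$, the Poincar\'e--Miranda theorem provides a point $(t_0,t_2)$ with $J_0=J_1=0$. As $\e\to0$, these points tend to the center of the square, which is the only zero of the limit. By Lemma \ref{L:6}, also $J_2=0$.

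The corresponding function $F$ solves \eqref{LCb} on the whole of $\T$, and $N$ is comparable to $\e+|s|$. So $F$ is smooth and satisfies \eqref{REG} with $\nu=\e$. We combine this with \eqref{est} and Lemma \ref{L:4}. For every fixed $R$, as $\e\to0$,
\begin{itemize}
\item $\theta(2\pi j+\e_j\,\cdot)\to\theta_\inn$ in $C^1([-R,R])$;
\item $\theta\to\theta_e$ in $C^1$ on the set where $|s|\ge1/R$.
\end{itemize}
In the remaining region, the mean of $|\theta-\frac\pi6\,{\rm sign}\,s|$ over $[s,2s]$ is at most $C(R^{-4/5}+\e^{1/2})$, by \eqref{neck} and \eqref{est}. Since $|\theta'|\le C/|s|$, we get $|\theta-\frac\pi6\,{\rm sign}\,s|<0.1$ there, provided that $R$ is large and $\e$ is small.

Hence $|\theta|<\pi/2$. By Lemma \ref{L:1}\,$(iii)$, $\theta$ has exactly six zeros on $\T$, all of them simple. Three lie near the endpoints of the cells. The other three lie at distance $o(\e)$ from the points $2\pi j$, and there $N=\e_j(1+o(1))$.

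As explained in Section \ref{Sec:2}, $F$ gives a solution of \eqref{eq:P} with $u<c$. Its period converges to $6\pi e^{-\la\tau_e\ra}$, and we rescale it to $2\pi$. By \eqref{phys}, the profile has exactly three crests and three troughs per period. The distances from the crests to the stagnation level are $\e_j^{2/3}(c_0+o(1))$, with a constant $c_0>0$. Since $\e_0/\e_1\to e^{-k\pi/\kappa}$ and $\e_2/\e_1\to e^{-l\pi/\kappa}$, we obtain $(ii)$. In particular, the three crests have different heights for small $\e$, so the minimal period is $2\pi$. This proves $(i)$.

Finally, a reflection which preserves the profile maps crests to crests of the same height. It would therefore fix all three crests modulo $2\pi$. A reflection of the circle has only two fixed points, and $(iii)$ follows.
\end{proof}

\end{document}
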